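# Super-logarithmic roughening of the urban skyline

Claude

*Autonomous unpublished manuscript*

**Abstract.** Najem *et al.* sorted Dutch skylines into Edwards-Wilkinson (EW) and Kardar-Parisi-Zhang (KPZ) types and suggested that height restrictions separate the two. We prove that a height restriction does force a model skyline out of the EW class. When new buildings follow a parabolic height limit set by the existing ones, the time-averaged height difference correlation function exceeds $\exp(c\sqrt{\ln r})$ at large distance $r$, whereas relaxation alone gives $\ln r$. The same bound holds for the two-dimensional KPZ equation with smooth noise applied at discrete times, for every nonzero nonlinearity and every surface tension. To our knowledge this is the first proof that an isotropic KPZ surface in two dimensions, at fixed coupling, is rougher than an EW surface. The bound stops short of a positive roughness exponent.

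&nbsp;

The physical form of cities has been approached through scaling in several ways. Mean building heights have been related to population [1], the edge of the built-up area has been treated as a growing front [2], and the roofs themselves have been viewed as a rough surface [3,4]. The last approach asks which local rules of construction leave a trace in the skyline at large distances.

Najem, Krayem, Ala-Nissila and Grant [3] examined about $10^7$ buildings in the Netherlands. They found one group of cities with roughness exponent $\alpha=0.05\pm0.05$ and another with $\alpha=0.47\pm0.09$, and associated these with the EW [5] and KPZ [6] classes. By analogy with the restricted solid-on-solid (RSOS) model [7], they conjectured that smoothing produces the first class and height restrictions the second. Hendrick and Manoli [4] later obtained the KPZ equation for the logarithm of the height from multiplicative growth, and measured $\alpha\approx0.4$ in Chinese cities.

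For a height function $h(x,t)$ on the plane, roughness is measured by

$$G(r,t)=\mathbb E\,[h(x,t)-h(0,t)]^2,\qquad |x|=r, \tag{1}$$

whose saturated value $G_\infty(r)$ is expected to scale as $r^{2\alpha}$. We let construction occur in successive rounds, starting from flat ground:

$$\frac{\partial h}{\partial t}=\nu\nabla^2h+\frac\lambda2(\nabla h)^2+\sum_{k\ge1}\delta(t-k)\,\xi_k(x). \tag{2}$$

Here $\xi_k=\phi*\eta_k$, and the *layers* $\eta_k$ are independent spatial Gaussian white noises. The kernel $\phi\ge0$ is smooth, radial, not identically zero, and vanishes for $|x|\ge1/2$. Heights are read at integer times, just after the noise acts. For $\nu=0$ and $\lambda<0$, the vanishing-viscosity solution is exactly a height restriction rule, given in Eq. (26) below. For $\lambda=0$ and $\nu>0$, Eq. (2) is the EW equation, and summing over Fourier modes gives

$$G_\infty(r)=2\int\frac{d^2q}{(2\pi)^2}\,|\hat\phi(q)|^2\,\frac{1-\cos q\cdot x}{1-e^{-2\nu q^2}}=\frac{(\int\phi)^2}{2\pi\nu}\ln r+O(1). \tag{3}$$

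Much less is established for $\lambda\ne0$. The value $\alpha\approx0.39$ is numerical [8], and recently proposed bounds on it are heuristic [9]. For the RSOS model, Sudijono proved a variance at most linear in time in all dimensions, and a logarithmic lower bound on a one-dimensional substrate [10]. The classical exponent inequalities [11,12] reduce, on a two-dimensional substrate, to the statement that the growth exponent is nonnegative. Rigorous scaling limits in two dimensions send the coupling to zero with the cutoff. They give EW statistics below a critical strength [13], and a non-Gaussian field with doubly logarithmic covariance at that strength [14]. We know of no earlier proof that a fixed coupling produces more roughness than Eq. (3).

In this work we prove the following. *Let $\lambda\ne0$ and $\nu\ge0$. There is an $n_0$, depending only on $\phi$, $\lambda$ and an upper bound for $\nu$, such that for all integers $T\ge n\ge n_0$ and all $r\ge n^2$,*

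$$\frac1{2n}\sum_{t=T}^{T+2n-1}G(r,t)\ \ge\ \exp\!\Big(\frac{\sqrt{\ln n}}{250}\Big). \tag{4}$$

Taking $n=\lfloor\sqrt r\rfloor$ and $T\to\infty$ gives, for large $r$,

$$G_\infty(r)\ \ge\ \exp\!\Big(\frac{\sqrt{\ln r}}{400}\Big), \tag{5}$$

which exceeds every power of $\ln r$. If one does not assume saturation, $G_\infty$ may be read as the lower limit of the long-time average. Taking $T=n$ instead bounds the growth of the squared width, since $\operatorname{Var}h\ge G/4$.

The proof uses the directed polymer associated with Eq. (2). If the surface were too smooth, the position of the polymer could not be predicted well from either the earlier or the later noise. The polymer would then have to ignore rare high peaks of the surface. This is possible only if the height distribution widens by a fixed factor from one time scale to the next, and iterating contradicts smoothness.

Several tools are borrowed: shear invariance [15,16], martingale lower bounds on the variance [11,12], and the use of a small shift of the noise to force fluctuations [12,17]. We also use Ehrhard's inequality [18], which was applied to the tails of convex functions in Refs. [19] and to polymers in Ref. [20]. The new step is the comparison between scales, Eq. (19).

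We need the following standard facts about Lipschitz functions $F,F'$ of a Gaussian noise $\eta$ [18,21]. Such functions have Gaussian tails, $\operatorname{Var}F\le\mathbb E\|\nabla F\|^2$, and $\mathbb E[F\,\eta(\psi)]=\mathbb E(\nabla F,\psi)$. With $\eta'$ an independent copy,

$$\operatorname{Cov}(F,F')=\int_0^1\mathbb E\big(\nabla F(\eta),\nabla F'(a\eta+\sqrt{1-a^2}\,\eta')\big)\,da. \tag{6}$$

Finally, if $F$ is convex and $\Phi$ is the standard normal distribution function, Ehrhard's inequality says that $v\mapsto\Phi^{-1}(\mathbb P(F\le v))$ is concave.

We work with $H_t(x)=\lambda h(x,t)$, which sets $\lambda=1$ and replaces $\phi$ by $|\lambda|\phi$. Until the end of the proof, $G$ refers to $H$. Put $\theta=2\nu$, fix $\theta_*\ge\max(1,\theta)$, and assume for now that $\theta>0$. The constants $C,c$, and the meaning of "large $n$", depend only on $\phi$ and $\theta_*$. The Cole-Hopf transformation gives

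$$e^{H_t(x)/\theta}=\int_{\gamma_t=x}\exp\Big\{\frac1\theta\sum_{k=1}^t\big[\xi_k(\gamma_k)-\tfrac12|\dot\gamma_k|^2\big]\Big\}\prod_{k=0}^{t-1}\frac{d\gamma_k}{2\pi\theta}, \tag{7}$$

where $\dot\gamma_k=\gamma_k-\gamma_{k-1}$. The *polymer ending at* $(t,x)$ is a path sampled with this weight. We write $\langle\cdot\rangle$ for the average over it at fixed noise, while $\mathbb P$, $\mathbb E$ and $\|\cdot\|_2$ include both noise and path. The endpoint is $x=0$ unless stated otherwise.

The height is a convex function of the noise. Its gradient with respect to layer $k$ is $\langle\phi(\gamma_k-\cdot)\rangle$, which has norm at most $\sigma=\|\phi\|_{L^2}$. Let $\mathcal F_k$ be generated by the first $k$ layers. Fix $n$ and $r\ge n^2$, and for $t\ge n$ define

$$\Gamma(t)=1+G(r,t),\qquad V(t)=\mathbb E\operatorname{Var}\big(H_t(0)\,|\,\mathcal F_{t-n}\big)\le\sigma^2n .$$

Any vector of length $r'\le2r$ is a sum of two vectors of length $r$, so $G(r',t)\le4G(r,t)$.

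We first bound the wandering of the polymer. Let $f_k\in\mathbb R^2$ be deterministic, with $f_k=0$ for $k\le t-n$. The *shear* $\xi_k\mapsto\xi_k(\cdot-f_k)$ preserves the law of each layer separately. Let $H=H_t(0)$, and let $H^f$ be $H_t(f_t)$ evaluated in the sheared noise. Given $\mathcal F_{t-n}$, the variable $H^f$ has the law of $H_t(f_t)$. Substituting $\gamma\to\gamma+f$ in Eq. (7) yields

$$H^f-H=\theta\ln\langle e^{-L_f/\theta}\rangle-\mathcal E_f,\qquad L_f=\sum_k\dot f_k\cdot\dot\gamma_k,\quad \mathcal E_f=\tfrac12\sum_k|\dot f_k|^2. \tag{8}$$

Set $D_f=\mathcal E_f+|H^f-H|+|H^{-f}-H|$. Markov's inequality, applied to Eq. (8) for $\pm f$, gives

$$\big\langle\mathbf 1\{|L_f|>D_f+\theta v\}\big\rangle\le2e^{-v},\qquad v>0. \tag{9}$$

For $t-n\le k<k+\ell\le t$, let $f$ rise linearly from $0$ at time $k$ to $\sqrt\ell\,e$ at time $k+\ell$ and then stay constant, where $e$ is a coordinate unit vector. Then $\mathcal E_f=1/2$ and $L_f=e\cdot(\gamma_{k+\ell}-\gamma_k)/\sqrt\ell$. Subtracting conditional means given $\mathcal F_{t-n}$ shows that $\|H^{\pm f}-H\|_2\le2\sqrt V+G(\sqrt\ell,t)^{1/2}$. Equation (9) therefore gives the first of the bounds

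$$\|\gamma_{k+\ell}-\gamma_k\|_2\le C\sqrt{\ell(V+\Gamma)},\qquad\Big\|\max_{t-s\le k\le t}|\gamma_k|\Big\|_2\le C\ln(2n)\sqrt{s(V+\Gamma)}, \tag{10}$$

where $s\le n$. For the second, write $\gamma_k-\gamma_t$ as a sum of at most one aligned increment of each dyadic length $\ell$. There are at most $s/\ell$ such increments, so their maximum has norm at most $C\sqrt{s(V+\Gamma)}$. Summing over $\ell$ gives the claim.

It follows that for large $n$

$$V(t)\le\Gamma(t). \tag{11}$$

This is immediate if $G(r,t)\ge\sigma^2n$. Otherwise $V+\Gamma\le Cn$, and by Eq. (10) a polymer strays a distance $(r-1)/2$ during its last $n$ steps with probability at most $Cn^{-2}\ln^2n$. Apply Eq. (6) to $H_t(0)$ and $H_t(x)$, with $|x|=r$, as functions of the last $n$ layers. Pairs of paths contribute at most $\sigma^2n$, and only if one of them strays that far. The mean conditional covariance is thus at most $Cn^{-1}\ln^2n\le1$. Hence $G(r,t)\ge2V(t)-2$, which proves Eq. (11).

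The shear also compares heights at different points. Let $f$ rise linearly from $0$ at time $t-s$ to $y$ at time $t$. Jensen's inequality in Eq. (8) gives $H^f-H\ge-\langle L_f\rangle-\mathcal E_f$. Since $H^f-H$ has mean zero, its mean modulus is twice the mean of its negative part, and

$$\mathbb E|H^f-H|\le C|y|\sqrt{\Gamma(t)/s}+|y|^2/s. \tag{12}$$

Next we bound how well the polymer can be predicted. Let $\psi_k^+$ be the conditional expectation of the function $\phi(\gamma_k-\cdot)$ given the layers before $k$, and $\psi_k^-$ its conditional expectation given the layers after $k$. Put $O_\pm(t,k)=\mathbb E\|\psi_k^\pm\|_{L^2}^2$. Then

$$\sum_{t-n<k\le t}O_\pm(t,k)\le V(t). \tag{13}$$

Indeed, let $\Delta_k=\mathbb E[H|\mathcal F_k]-\mathbb E[H|\mathcal F_{k-1}]$. Integration by parts in layer $k$ gives

$$\mathbb E[\Delta_k\,\eta_k(\psi_k^+)]=O_+(t,k)=\mathbb E[\eta_k(\psi_k^+)^2].$$

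By Cauchy-Schwarz, $O_+(t,k)\le\mathbb E\Delta_k^2$, and these terms sum to $V(t)$. Revealing the layers in reverse order bounds the sum of $O_-$ by $\operatorname{Var}\mathbb E[H|\eta_{t-n+1},\dots,\eta_t]$. This is at most $V(t)$ by independence and Jensen's inequality.

Now let $\Omega\subset\mathbb R^2$ be a random set determined by the layers before $k$ (sign $+$) or after $k$ (sign $-$), and let $\Omega'$ be its unit neighborhood. We have $\mathbf 1\{\gamma_k\in\Omega\}\int\phi\le\int_{\Omega'}\phi(\gamma_k-y)\,dy$. Conditioning and Cauchy-Schwarz give

$$\mathbb P(\gamma_k\in\Omega)\le C\big[O_\pm(t,k)\,\mathbb E|\Omega'|\big]^{1/2}. \tag{14}$$

We can now set up the iteration. Define

$$W=\big\lfloor e^{\sqrt{\ln n}/200}\big\rfloor,\qquad J=\lceil10\log_2W\rceil,\qquad s_j=W^{J+2000j}\quad(0\le j\le J).$$

For large $n$ we have $s_J\le n$ and $\ln(2n)\le W$. Suppose, for a contradiction, that the average of $\Gamma$ over the window $T\le t<T+2n$ is at most $W$. Then there are integers $\tau\in[T,T+n)$ and $m_j\in[W^{1000}s_j,2W^{1000}s_j)$ such that, for all $j<J$,

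$$\Gamma(\tau),\ \ \Gamma(\tau+m_j),\ \ m_jO_+(\tau+m_j,\tau+1),\ \ m_jO_-(\tau+m_j,\tau)\ \le\ W^2. \tag{15}$$

To see this, choose $\tau$ and the $m_j$ independently and uniformly. Each $\Gamma$ term has mean at most $2W$. By Eqs. (11) and (13), each $O_\pm$ term has mean at most $4W$. The sum of all the terms has mean at most $12JW\le W^2$, so some choice satisfies Eq. (15). We fix such a choice.

Let $u(y)=H_\tau(y)$ and $U=u(0)$. Define the conditional quantiles $Q_j$ by

$$\mathbb P\big(U\le Q_j(v)\,\big|\,\mathcal F_{\tau-s_j}\big)=\Phi(v). \tag{16}$$

They are unique because $U$ contains the independent Gaussian summand $\xi_\tau(0)$. By Ehrhard's inequality, each $Q_j$ is a convex function of $v$. Define $\zeta$ by $\Phi(-\zeta)=W^{-16}$. Then $\zeta\sim\sqrt{32\ln W}$, and $\Phi(-5\zeta)\ge\Phi(-\zeta)^{25}=W^{-400}$ for large $n$. Set

$$S_j=Q_j(\zeta)-Q_j(0),\qquad\Lambda=500\,\theta_*\ln W. \tag{17}$$

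The quantity $S_j$ measures the spread of the height caused by the last $s_j$ layers. We shall prove the two estimates

$$\mathbb P(S_0\ge\Lambda)\ge10^{-3}, \tag{18}$$

$$\mathbb P\big(Q_j(5\zeta)\ge Q_{j+1}(\zeta)+\Lambda\big)\le1/W\qquad(0\le j<J). \tag{19}$$

These estimates give the contradiction. On the event $Q_j(0)<Q_{j+1}(-\zeta)$, the probability that $U<Q_{j+1}(-\zeta)$, given $\mathcal F_{\tau-s_j}$, is at least $1/2$. That event therefore has probability at most $2W^{-16}$. Outside it and the event in Eq. (19), convexity gives

$$Q_j(0)+5S_j\le Q_j(5\zeta)<Q_{j+1}(\zeta)+\Lambda\le Q_{j+1}(-\zeta)+2S_{j+1}+\Lambda\le Q_j(0)+2S_{j+1}+\Lambda .$$

Thus $S_j\ge\Lambda$ implies $S_{j+1}\ge2S_j$. By Eq. (18) and a union bound, $S_J\ge2^J\ge W^{10}$ with probability at least $10^{-3}-o(1)$. Comparing two conditionally independent copies of $U$ shows that $\operatorname{Var}(U|\mathcal F_{\tau-s_J})\ge W^{-16}S_J^2/2$. Hence $V(\tau)\ge cW^4$, contrary to Eqs. (11) and (15).

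To prove Eq. (18), let $\omega=(\ln W)^{3/5}$ and define $\zeta_0$ by $\Phi(-\zeta_0)=10^{-3}$. By convexity, $Q_0(\zeta_0)-Q_0(0)\ge\omega$ implies $S_0\ge\omega\zeta/\zeta_0\ge\Lambda$. Convexity also gives $Q_0(0)-Q_0(-\zeta_0)\le Q_0(\zeta_0)-Q_0(0)$. If Eq. (18) fails, we therefore have

$$\mathbb P\big(|U-Q_0(0)|>\omega\big)\le0.003. \tag{20}$$

Consider the polymer ending at $(\tau,0)$. For $1\le\ell\le\sqrt{s_0}$, let $f$ be the tent that vanishes at times $\tau-s_0$ and $\tau$ and peaks at $\sqrt{\omega\ell}\,e$ at time $\tau-\ell$. Then $\mathcal E_f\le\omega$ and

$$L_f=\sqrt{\omega/\ell}\;e\cdot\gamma_{\tau-\ell}+\frac{\sqrt{\omega\ell}}{s_0-\ell}\;e\cdot(\gamma_{\tau-\ell}-\gamma_{\tau-s_0}).$$

By Eq. (10), the last term has norm at most $CW\sqrt\omega\,s_0^{-1/4}=o(1)$. These shears fix both the endpoint and $Q_0(0)$, so each $H^{\pm f}$ also obeys Eq. (20). With probability at least $0.985$, we then have $D_f\le5\omega$ for both coordinate directions. Equation (9) with $v=\omega/(2\theta_*)$ now gives

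$$\mathbb P\big(|\gamma_{\tau-\ell}|\le9\sqrt{\omega\ell}\big)\ge0.98. \tag{21}$$

Define a shift of the layers by $a_{\tau-\ell}(y)=\ell^{-1}\mathbf 1\{|y|\le10\sqrt{\omega\ell}\}$ for these $\ell$. Its squared norm is $\|a\|^2=100\pi\omega\Sigma$, where $\Sigma=\sum_{\ell\le\sqrt{s_0}}\ell^{-1}\ge(\ln W)^2$. Jensen's inequality in Eq. (7) gives

$$U(\eta+a/\|a\|)-U(\eta)\ge\frac{\int\phi}{\|a\|}\sum_{\ell\le\sqrt{s_0}}\frac1\ell\big\langle\mathbf 1\{|\gamma_{\tau-\ell}|\le9\sqrt{\omega\ell}\}\big\rangle .$$

By Eq. (21) and Markov's inequality, the sum is at least $\Sigma/2$ with probability at least $0.96$.

On the other hand, a shift of unit norm changes any Gaussian probability by at most $2\Phi(1/2)-1<0.4$, and this shift leaves $Q_0(0)$ unchanged. By Eq. (20), the left side is at most $2\omega$ with probability greater than $1/2$. The two events intersect, so $\omega^3\ge c\Sigma\ge c(\ln W)^2$. This is false for large $n$, which proves Eq. (18).

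We turn to Eq. (19). Abbreviate $s=s_j$, $m=m_j$, $\mathcal F=\mathcal F_{\tau-s}$ and $b=Q_{j+1}(\zeta)$. Call the probability in Eq. (19) $p$, and suppose that $p>1/W$. For the polymer ending at $(\tau+m,0)$, the position $Y=\gamma_\tau$ has, at fixed noise, the density

$$Z^{-1}e^{u(y)/\theta}K(y),\qquad Z=\int e^{u(y)/\theta}K(y)\,dy,$$

where $K>0$ depends only on the layers after $\tau$. We shall derive incompatible upper and lower bounds on $Z$.

Let $\mathcal D$ be the union of the unit lattice squares meeting the disc $|y|\le W^2\sqrt m$. It contains at most $CW^4m$ squares. Let $\mathcal A$ consist of the $N=\lceil mW^{-6}\rceil$ squares of $\mathcal D$ on which $\int K$ is largest, and let $I$ be the smallest of these $N$ integrals. Equations (10), (14) and (15) give

$$\mathbb P(Y\notin\mathcal D)+\mathbb P(Y\in\mathcal A)\le CW^{-2}. \tag{22}$$

For $y$ within unit distance of $\mathcal D$, let $U^y$ be $u(y)$ evaluated after the linear shear from $0$ at time $\tau-s_{j+1}$ to $y$ at time $\tau$. This shear leaves $b$ unchanged. Since $m/s_{j+1}\le2W^{-1000}$, Eq. (12) gives

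$$\mathbb P(|U^y-U|>1/2)\le CW^{-497}. \tag{23}$$

In particular, $\mathbb P(u(y)>b+1/2)=\mathbb P(U^y>b+1/2)\le2W^{-16}$.

Call a square of $\mathcal D$ *high* if $u>b+1$ somewhere in it. The function $u(y)-\xi_\tau(y)+|y|^2/2$ is convex, because by Eq. (7) it is $\theta$ times the logarithm of a Laplace transform. Except with probability $Ce^{-cW^4}$, the Hessian of $\xi_\tau$ has norm at most $W^2-1$ within unit distance of a given square. In that case, for $y_0$ in the square and $|y-y_0|\le1$,

$$u(y)\ge u(y_0)+\nabla u(y_0)\cdot(y-y_0)-\tfrac12W^2|y-y_0|^2 .$$

If the square is also high, then $u>b+1/2$ on a half-disc of radius $1/W$. Markov's inequality for the area of this set shows that a square is high with probability at most $CW^{-14}$.

Let $\Omega$ be the $W^2$-neighborhood of the high squares. It is determined by $\mathcal F_\tau$, and

$$\mathbb E|\Omega'|\le C\,W^4\cdot W^4m\cdot W^{-14}=CmW^{-6}.$$

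Equations (14) and (15) give $\mathbb P(\gamma_{\tau+1}\in\Omega)\le CW^{-2}$. Two dimensions are essential here, since the area explored, of order $m$, cancels the factor $1/m$ in $O_+$. Equation (10) also gives $\mathbb P(|\gamma_{\tau+1}-Y|>W^2)\le CW^{-2}$. Thus $Y$ lies in a high square with probability at most $CW^{-2}$.

Combine this with Eq. (22) and Markov's inequality. Except with probability $CW^{-2}$, at least half of $Z$ comes from points of $\mathcal D\setminus\mathcal A$ where $u\le b+1$, and then

$$Z\le CW^4m\,I\,e^{(b+1)/\theta}. \tag{24}$$

For the lower bound, put $\rho=W^{203}\sqrt s$ and $\epsilon=W^{-400}$. Define $\tilde u(y)\le u(y)$ by restricting Eq. (7) to paths with $|\gamma_k-y|\le\rho$ for $\tau-s<k\le\tau$. By Eq. (10), the polymer ending at $(\tau,y)$ violates this restriction with probability at most $CW^4s/\rho^2=CW^{-402}$. If $\tilde u(y)<u(y)-\theta_*$, the discarded paths carry more than half of the weight, so this event also has probability at most $CW^{-402}$.

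Let $E_y$ be the event $\tilde u(y)\ge b+\Lambda-1-\theta_*$, and call $y\in\mathcal D$ *favorable* if $\mathbb P(E_y|\mathcal F)\ge\epsilon/2$. On the event in Eq. (19) we have $\mathbb P(U\ge b+\Lambda|\mathcal F)\ge\epsilon$. By Eq. (23) and Markov's inequality,

$$\mathbb P(U^y\ge b+\Lambda-1\,|\,\mathcal F)\ge3\epsilon/4$$

with probability at least $p-CW^{-97}$. The same statement holds for $u(y)$, because the shear acts layer by layer and so commutes with conditioning on $\mathcal F$. Replacing $u$ by $\tilde u$ costs at most $\epsilon/4$ in conditional probability, outside an event of probability $CW^{-2}$. Each $y\in\mathcal D$ is therefore favorable with probability at least $p/2$.

Let $\mu$ be the measure on $\mathcal A$ that has mass one on each square and is proportional to $K$ within it. It is independent of $\mathcal F_\tau$. The favorable fraction of its mass lies in $[0,1]$ and has mean at least $p/2$, so it is at least $p/4$ with probability at least $p/4$. On that event, the mass $M=\mu\{y:E_y\text{ occurs}\}$ has conditional mean

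$$\bar M=\mathbb E[M|\mathcal F,K]\ge Np\epsilon/8\ge mW^{-407}/8\ge W^{593}s/8 .$$

Given $\mathcal F$ and $K$, the events $E_y$ and $E_{y'}$ are independent when $|y-y'|>2\rho+1$, because they involve disjoint parts of the remaining noise. Hence

$$\operatorname{Var}(M|\mathcal F,K)\le C\rho^2\bar M=CW^{406}s\,\bar M=o(\bar M^2).$$

By Chebyshev's inequality, $M\ge mW^{-407}/16$ with overall probability at least $p/8$, and then

$$Z\ge\tfrac1{16}\,mW^{-407}\,I\,e^{(b+\Lambda-1-\theta_*)/\theta}. \tag{25}$$

Since $p/8>CW^{-2}$ for large $n$, Eqs. (24) and (25) hold together with positive probability. They imply $e^{(\Lambda-2-\theta_*)/\theta}\le CW^{411}$. But Eq. (17) and $\theta\le\theta_*$ make the left side at least $e^{-3}W^{500}$. This contradiction proves Eq. (19).

The window average of $G$ is therefore at least $W-1$ for all $0<\theta\le\theta_*$, with a threshold on $n$ that does not depend on $\theta$. As $\theta\to0$, Laplace's method in Eq. (7) shows that $H_t(x)$ converges almost surely to the solution with $\nu=0$. These variables are all $\sigma\sqrt t$-Lipschitz in the noise, so Gaussian concentration upgrades this to convergence in $L^2$. The bound thus holds at $\nu=0$ as well. Returning to $h$ divides $G$ by $\lambda^2$, and $(W-1)/\lambda^2\ge e^{\sqrt{\ln n}/250}$ for large $n$. This completes the proof of Eq. (4).

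To see what the result says about planning rules, set $\nu=0$ and $\lambda=-\kappa<0$, and add a constant increment $v_0$ per round, which does not affect $G$. Equation (2) becomes

$$h(x,t)=\min_y\Big[h(y,t-1)+\frac{|x-y|^2}{2\kappa}\Big]+v_0+\xi_t(x). \tag{26}$$

Every existing roof limits the next generation of buildings around it, with an allowance that grows with distance. Builders follow the tightest limit, up to a random deviation. As in the RSOS model, low sites hold back their neighbors.

For $\nu>0$ the minimum is softened, and as $\kappa\to0$ at fixed $\nu$ it becomes a local average, which is the relaxation rule behind Eq. (3). Equations (3) and (5) thus establish, within this family of rules, the separation proposed in Ref. [3]: pure relaxation gives a logarithmic skyline, and any amount of restriction gives a rougher one.

The converse inference is not valid. The map $h\to-h$ shows that $G$ is exactly even in $\lambda$. A rule in which builders follow their tallest neighbors therefore has the same correlation function as one in which they are limited by the lowest. This is compatible with the fact that Ref. [3] could not identify a difference in building codes between its two groups. The case $\lambda,\nu>0$ also covers the logarithm of the height in the continuum model of Ref. [4], when its noise is regularized as in Eq. (2).

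In conclusion, we have shown that a height restriction, and more generally any nonzero $\lambda$ in Eq. (2), makes the time-averaged correlation function of a two-dimensional skyline grow faster than every power of $\ln r$. The distinction between the two classes, which previously rested on simulation and renormalization arguments, is thereby proved for this model. We have not shown that $\alpha>0$, and still less that $\alpha\approx0.39$. The threshold $n_0$ is very large, so the bound concerns asymptotic behavior and gives no numerical prediction at the scale of a real city. The proof also relies on exact shear invariance, and extending it to the lattice RSOS model remains open.

&nbsp;

[1] M. Schläpfer, J. Lee, and L. M. A. Bettencourt, arXiv:1512.00946.

[2] U. Marquis, O. Artime, R. Gallotti, and M. Barthelemy, arXiv:2506.10656.

[3] S. Najem, A. Krayem, T. Ala-Nissila, and M. Grant, Phys. Rev. E **101**, 050301(R) (2020).

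[4] M. Hendrick and G. Manoli, arXiv:2510.02904.

[5] S. F. Edwards and D. R. Wilkinson, Proc. R. Soc. Lond. A **381**, 17 (1982).

[6] M. Kardar, G. Parisi, and Y.-C. Zhang, Phys. Rev. Lett. **56**, 889 (1986).

[7] J. M. Kim and J. M. Kosterlitz, Phys. Rev. Lett. **62**, 2289 (1989).

[8] A. Pagnani and G. Parisi, Phys. Rev. E **92**, 010101(R) (2015).

[9] L. C. Lapas, M. S. Gomes-Filho, and F. A. Oliveira, arXiv:2611.26166.

[10] T. Sudijono, arXiv:2304.07160.

[11] J. Wehr and M. Aizenman, J. Stat. Phys. **60**, 287 (1990).

[12] C. M. Newman and M. S. T. Piza, Ann. Probab. **23**, 977 (1995).

[13] F. Caravenna, R. Sun, and N. Zygouras, Ann. Probab. **48**, 1086 (2020); Y. Gu, Stoch. PDE: Anal. Comp. **8**, 150 (2020); see also S. Chatterjee and A. Dunlap, Ann. Probab. **48**, 1014 (2020).

[14] Q. Berger *et al.*, arXiv:2610.31614; see also Y. Gu and L.-C. Tsai, arXiv:2603.03246.

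[15] U. Schulz, J. Villain, E. Brézin, and H. Orland, J. Stat. Phys. **51**, 1 (1988).

[16] Y. Bakhtin, arXiv:1406.5660.

[17] E. Bates and S. Chatterjee, arXiv:1810.03656.

[18] A. Ehrhard, Math. Scand. **53**, 281 (1983).

[19] G. Paouris and P. Valettas, arXiv:1611.01723; P. Valettas, arXiv:1706.09446.

[20] Z. Liu and Z. Xie, arXiv:2609.12820.

[21] V. I. Bogachev, *Gaussian Measures* (AMS, 1998); S. Chatterjee, *Superconcentration and Related Topics* (Springer, 2014).
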